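# A derivation of Forchheimer's correction to Darcy's law for dilute porous media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We homogenise the three-dimensional Navier–Stokes equations in a dilute array of obstacles whose particle Reynolds number does not tend to zero. The flow around each obstacle is then nonlinear and has a wake of infinite kinetic energy, so the usual Stokes correctors cannot be used. Below a threshold for the Reynolds number that depends only on the shape of the obstacles, we prove that Leray–Hopf solutions converge to the solution of a Darcy or an Euler system with nonlinear friction. The first correction to linear friction is Forchheimer's quadratic term. The proof adapts a projection trick that Gangl and Sturm introduced for topological derivatives.

## 1 Introduction

Darcy's law states that the force needed to drive a fluid through a porous medium is proportional to its velocity $u$. To account for inertia in the pores, Forchheimer [9] added in 1901 an empirical term proportional to $|u|u$. Linear friction laws have since been derived by homogenisation in many settings. We refer to Tartar [18] for fixed porosity, and to Allaire [1] and Feireisl, Namlyeyeva and Nečasová [6] for dilute arrays.

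Much less is known when inertia matters on the scale of one obstacle. For steady flow through a periodic medium of fixed porosity, nonlinear filtration laws were justified in [3, 16]. These laws expand in polynomials of $u$, and for isotropic media the first correction is cubic [17]. A term $|u|u$ is predicted for dilute arrays by the formal asymptotics of Kaneda [14] and of Cheng and Papanicolaou [5].

The closest rigorous work is that of Höfer [13], who considers obstacles of size $\varepsilon^\alpha$ at distance $\varepsilon$ in a fluid of viscosity $\varepsilon^\gamma$. He obtains the Euler, Euler–Brinkman and Darcy equations in the regimes where the particle Reynolds number is negligible. The friction is then linear. In [13, 15] this number may stay away from zero only if the obstacles leave no trace in the limit. The case $\gamma=\alpha\in(1,3/2]$, where a nonlinear friction is expected, has to our knowledge remained open.

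We treat this case. Let $\mathsf D=\mathbf R^3/\mathbf Z^3$, $1<\alpha\le 3/2$, $a=\varepsilon^\alpha$ and $\kappa=\varepsilon^3/a^2$. Given obstacles $\omega_\varepsilon=\bigcup_i(x_i+a\omega)$ at mutual distance of order $\varepsilon$, we study

$$
\kappa\,(\partial_tu_\varepsilon+u_\varepsilon\cdot\nabla u_\varepsilon-a\Delta u_\varepsilon)+\nabla p_\varepsilon=f,\quad \operatorname{div}u_\varepsilon=0\ \text{ in }\mathsf D\setminus\overline{\omega_\varepsilon},\qquad u_\varepsilon=0\ \text{ on }\omega_\varepsilon. \tag{1.1}
$$

The viscosity equals the size of the obstacles, so $|u_\varepsilon|$ is the particle Reynolds number. The factor $\kappa$ makes the force comparable to the total drag. We obtain:

- a nonlinear Darcy law for $\alpha<3/2$, and an Euler system with nonlinear friction for $\alpha=3/2$;
- convergence of all Leray–Hopf solutions, without periodicity of the array or smoothness of $\omega$;
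- Forchheimer's term, with an explicit coefficient, as the leading nonlinear part of the limit.

Our starting point is the treatment of a small inclusion in a quasi-linear medium by Gangl and Sturm [12]. They do not cut off the solution of the nonlinear inner problem, which would require knowing its behaviour at infinity. Instead they project it onto functions of bounded support, show by density that the projections converge, and conclude by monotonicity. We do the same with the steady flow past one obstacle, in a norm that also controls the Oseen term. Hence no pointwise description of the wake is needed. As in [13, 15], the global argument is a relative energy estimate.

There is one difficulty that does not occur in [12]. The wake is not square integrable, so the stability constants blow up as the projection becomes more accurate, unless the wake is aligned with the true ambient velocity. We therefore choose the wakes according to $u_\varepsilon$ itself, and we prove that this choice needs to be updated only slowly.

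Section 2 states the result and Section 3 sets up the relative energy method. Section 4 proves convergence. Section 5 compares the limit with Forchheimer's formula and solves the limit equations.

## 2 Assumptions and main results

### 2.1 Preliminaries: notation and definitions

**Function spaces.** We write $\|\cdot\|_q$ for the $L_q$ norm, $B_r$ for the ball of radius $r$ about $0$, and $\hat g(k)=\int e^{-ik\cdot y}g\,dy$. The Leray projection, on $\mathsf D$ or $\mathbf R^3$, and its symbol are denoted by $\mathbb P$.

We fix a nonempty open set $\omega\subset B_1$ and use the solenoidal Beppo-Levi space

$$
V=\{Z\in L_6(\mathbf R^3)^3:\ \nabla Z\in L_2,\ \operatorname{div}Z=0\},\qquad (Z,Z')_V=\int\nabla Z:\nabla Z' .
$$

Let $V_0$ be the subspace of fields that vanish on $\omega$. For $\xi\in\mathbf R^3$, let $X_\xi$ consist of all $K\in V$ with

$$
\|K\|_{X_\xi}^2:=\|K\|_V^2+\|\xi\cdot\nabla K\|_{V^*}^2+\|K\|_3^2<\infty .
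$$

Here $\|\xi\cdot\nabla K\|_{V^*}^2=(2\pi)^{-3}\int(\xi\cdot k)^2|k|^{-2}|\hat K|^2dk$. Spaces of this kind were used by Galdi [11].

Finally, $V_\varepsilon$ is the space of solenoidal fields in $H^1(\mathsf D)^3$ that vanish on $\omega_\varepsilon$, and $H_\varepsilon$ is its closure in $L_2$. We set $b=(\kappa a)^{1/2}=(\varepsilon^3/a)^{1/2}$, so that $a\ll\varepsilon\ll b\ll1$.

**Definition 2.1 (Leray–Hopf solution).** Let $f\in L_2((0,T)\times\mathsf D)^3$ and $u_\varepsilon^0\in H_\varepsilon$. A Leray–Hopf solution of (1.1) is a weakly continuous map $u_\varepsilon:[0,T]\to H_\varepsilon$ in $L_2(0,T;V_\varepsilon)$ with $u_\varepsilon(0)=u_\varepsilon^0$ such that, for all $t$ and all $w\in W^{1,\infty}(0,T;V_\varepsilon)$,

$$
\kappa\Big[\int_{\mathsf D}u_\varepsilon\cdot w\Big]_0^t=\int_0^t\!\!\int_{\mathsf D}\kappa(\partial_tw+u_\varepsilon\cdot\nabla w)\cdot u_\varepsilon-b^2\nabla u_\varepsilon:\nabla w+f\cdot w, \tag{2.1}
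$$

$$
\frac\kappa2\big[\|u_\varepsilon\|_2^2\big]_0^t+b^2\int_0^t\|\nabla u_\varepsilon\|_2^2\le\int_0^t\!\!\int_{\mathsf D}f\cdot u_\varepsilon . \tag{2.2}
$$

Such solutions exist by Galerkin's method.

**Definition 2.2 (exterior flow and drag).** For $K\in X_\xi$ and $Z\in V$ put

$$
N_\xi(K;Z)=(K,Z)_V+\langle\xi\cdot\nabla K,Z\rangle-\int(K\cdot\nabla Z)\cdot K .
$$

An exterior flow with drag $F(\xi)\in\mathbf R^3$ is a field $K_\xi\in X_\xi$ with $K_\xi=-\xi$ on $\omega$ such that

$$
N_\xi(K_\xi;Z)=F(\xi)\cdot\zeta\qquad\text{for all }\zeta\in\mathbf R^3\text{ and all }Z\in V\text{ with }Z=-\zeta\text{ on }\omega. \tag{2.3}
$$

Thus $\xi+K_\xi$ is a steady Navier–Stokes flow past $\omega$ with velocity $\xi$ at infinity, and $F(\xi)$ is the force on $\omega$.

The Stokes counterpart is the unique $W\xi\in V_0^\perp$ that equals $-\xi$ on $\omega$. It defines the symmetric positive definite resistance matrix $M$ by $M\xi\cdot\zeta=(W\xi,W\zeta)_V$. For $\omega=B_1$, Stokes' law gives $M=6\pi I$.

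### 2.2 Main results

Let $\mathsf D_i=x_i+B_{\varepsilon/2}$ and $n_\varepsilon=\frac6\pi\sum_i\mathbf 1_{\mathsf D_i}$, so that each $\mathsf D_i$ carries the mass $\varepsilon^3$.

**Assumption A.** The centres $x_i=x_i^\varepsilon$ have the following properties.

(i) $|x_i-x_j|\ge\varepsilon$ for $i\ne j$.

(ii) There are a continuous function $n>0$ on $\mathsf D$ and partitions of $\mathsf D$ into cubes of side $d_\varepsilon=o(b)$ such that $\|\mathcal A_\varepsilon n_\varepsilon-n\|_\infty\to0$. Here $\mathcal A_\varepsilon$ replaces a function by its mean on each cube.

A cubic lattice satisfies this with $d_\varepsilon=\varepsilon$ and $n=1$. Since $b/\varepsilon\to\infty$, the cubes may also contain many irregularly placed centres.

**Main Theorem.** There is $r_0>0$, depending only on $\omega$, such that the exterior flow exists and is unique for $|\xi|\le r_0$ and the following holds. Let Assumption A be satisfied, and let $u_\varepsilon$ be Leray–Hopf solutions of (1.1).

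(a) Let $1<\alpha<3/2$ and $\kappa\|u_\varepsilon^0\|_2^2\to0$. Suppose that $|u|\le r_0$ almost everywhere and

$$
nF(u)+\nabla p=f,\qquad\operatorname{div}u=0 . \tag{2.4}
$$

Then $u_\varepsilon\to u$ strongly in $L_2((0,T)\times\mathsf D)^3$.

(b) Let $\alpha=3/2$. Suppose that $u\in L_\infty(0,T;W^{1,\infty})\cap H^1(0,T;L_2)$ satisfies $|u|\le r_0$ and

$$
\partial_tu+u\cdot\nabla u+nF(u)+\nabla p=f,\qquad\operatorname{div}u=0 . \tag{2.5}
$$

If $u_\varepsilon^0\to u(0)$ in $L_2$, then $u_\varepsilon\to u$ in $L_\infty(0,T;L_2)$.

(c) On $\overline{B_{r_0}}$ the map $F$ is strongly monotone and of class $C^{1,1/10}$. With $e=\xi/|\xi|$,

$$
F(\xi)\cdot\xi=M\xi\cdot\xi+\frac{3|Me|^2-(Me\cdot e)^2}{32\pi}\,|\xi|^3+o(|\xi|^3)\qquad(\xi\to0). \tag{2.6}
$$

For $\omega=B_1$ we have $F(\xi)=6\pi\big(1+\frac38|\xi|+o(|\xi|)\big)\xi$.

**Remark 2.3.** Solutions of (2.4) and (2.5) with the required properties are constructed in Proposition 5.1. Part (a) also covers all steady weak solutions of (1.1). Indeed, these are time-independent Leray–Hopf solutions, they are bounded in $L_2$ by (2.2) and Lemma 3.1, and $\kappa\to0$.

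**Remark 2.4.** The threshold $r_0$ does not depend on $\varepsilon$, $\alpha$, $T$ or the array. We do not compute it, and we make no claim above it. Some threshold is to be expected, since steady wakes are observed to become unstable at large Reynolds numbers.

## 3 Relative energy framework

We first fix a local extension operator. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, let $\chi_\lambda=\chi(\cdot/\lambda)$, and put

$$
E_\lambda g(y)=\chi_\lambda(y)g(y)+\nabla\chi_\lambda(y)\times\int_0^1s\,g(sy)\times y\,ds .
$$

Then $E_\lambda g$ is supported in $B_{2\lambda}$ and equals $g$ on $B_\lambda$. If $\operatorname{div}g=0$, the integral is a vector potential of $g$, so $E_\lambda g$ is solenoidal. For $q\in\{2,\infty\}$, Minkowski's inequality gives

$$
\|E_\lambda g\|_q\le C\|g\|_{L_q(B_{2\lambda})},\qquad\|\nabla E_\lambda g\|_q\le C\|\nabla g\|_{L_q(B_{2\lambda})}+C\lambda^{-1}\|g\|_{L_q(B_{2\lambda})}. \tag{3.1}
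$$

Let $\ell\ge2$. A *cell field* is a solenoidal $z\in H^1(B_\ell)^3$ that vanishes on $\omega$. We write $\bar z$ for its mean, $g=\|\nabla z\|_{L_2(B_\ell)}$ and $Z=E_{\ell/2}(z-\bar z)$. Since $Z=-\bar z$ on $\omega$, the Poincaré and Sobolev inequalities give

$$
\|Z\|_V\le Cg,\qquad|\bar z|\le c_0g, \tag{3.2}
$$

where $C$ and $c_0$ depend only on $\omega$.

Every $z\in V_\varepsilon$ defines cell fields $z_i(y)=z(x_i+ay)$ with $\ell=\varepsilon/(2a)$. By scaling, the corresponding numbers $g_i$ satisfy

$$
\varepsilon^3\sum_ig_i^2\le b^2\|\nabla z\|_2^2 . \tag{3.3}
$$

**Lemma 3.1.** For small $\varepsilon$, all $z\in V_\varepsilon$ and all Lipschitz fields $\Phi$,

$$
\|z\|_2\le Cb\|\nabla z\|_2,\qquad\Big|\int_{\mathsf D}n\,\Phi\cdot z-\varepsilon^3\sum_i\Phi(x_i)\cdot\bar z_i\Big|\le o(1)\,\|\Phi\|_{W^{1,\infty}}\,b\|\nabla z\|_2 .
$$

Here $C$ depends only on $\omega$ and $n$, and $o(1)$ is independent of $z$ and $\Phi$.

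*Proof.* We have $\|z-\mathcal A_\varepsilon z\|_2\le Cd_\varepsilon\|\nabla z\|_2$ and $\mathcal A_\varepsilon n_\varepsilon\ge\frac12\min n$. Hence

$$
\|\mathcal A_\varepsilon z\|_2^2\le C\int n_\varepsilon|\mathcal A_\varepsilon z|^2\le C\varepsilon^3\sum_i|\bar z_i|^2+C(\varepsilon^2+d_\varepsilon^2)\|\nabla z\|_2^2 .
$$

With (3.2) and (3.3), this proves the first bound.

Let $\psi=\Phi\cdot z$. The sum in the second bound differs from $\int n_\varepsilon\psi$ by at most $C\varepsilon\|\nabla\Phi\|_\infty\|z\|_2$. Moreover,

$$
\Big|\int(n_\varepsilon-n)\psi\Big|=\Big|\int n_\varepsilon(\psi-\mathcal A_\varepsilon\psi)+\int(\mathcal A_\varepsilon n_\varepsilon-n)\psi\Big|\le Cd_\varepsilon\|\nabla\psi\|_2+o(1)\|\psi\|_2 .
$$

We conclude by the first bound and $d_\varepsilon=o(b)$. ∎

If $\kappa\|u_\varepsilon^0\|_2^2$ is bounded, as we assume from now on, then (2.2) and Lemma 3.1 yield

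$$
\limsup_{\varepsilon\to0}\int_0^T\big(\|u_\varepsilon\|_2^2+b^2\|\nabla u_\varepsilon\|_2^2\big)\,dt<\infty . \tag{3.4}
$$

**Lemma 3.2.** Let $w\in W^{1,\infty}(0,T;V_\varepsilon)$ and $z=u_\varepsilon-w$. Then

$$
\frac\kappa2\big[\|z\|_2^2\big]_0^t+b^2\int_0^t\|\nabla z\|_2^2\le\int_0^t\mathcal I,
$$

where

$$
\mathcal I=\int_{\mathsf D}f\cdot z-\kappa(\partial_tw+u_\varepsilon\cdot\nabla w)\cdot z-b^2\nabla w:\nabla z .
$$

*Proof.* Subtract (2.1) from (2.2), add $\frac\kappa2[\|w\|_2^2]_0^t=\kappa\int_0^t\int\partial_tw\cdot w$, and use $\int(u_\varepsilon\cdot\nabla w)\cdot w=0$. ∎

The lemma allows $w$ to depend on $u_\varepsilon$. We will use this freedom.

## 4 The nonlinear friction law

### 4.1 Analysis of the exterior problem

The existence of slow exterior flows is classical [7, 10]. We include a construction because we need to control the dependence on $\xi$, including its direction, uniformly near $\xi=0$. In Sections 4.1 and 4.2, constants $C$ depend only on $\omega$ and on the exponents involved.

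**Theorem 4.1.** There is $r_1\in(0,1)$ with the following properties.

(i) For $|\xi|\le r_1$ there is a unique exterior flow. It satisfies $\hat K_\xi\in L_{3/2}$, $\|K_\xi\|_V\le C|\xi|$ and $\|K_\xi\|_3\le C|\xi|^{3/5}$.

(ii) If $|\xi|,|\eta|\le r\le r_1$, then

$$
|F(\xi)-F(\eta)-M(\xi-\eta)|\le Cr^{2/5}|\xi-\eta| . \tag{4.1}
$$

(iii) $F\in C^{1,1/10}(\overline{B_{r_1}})$.

*Proof.* We decrease $r_1$ finitely many times without further mention.

*Step 1: spaces.* For $1<q\le2$, let $Y_q$ be the Banach space of real solenoidal fields with $\hat U\in L_{1,\rm loc}$ and

$$
\|U\|_{(q)}:=\|\hat U\|_{L_q(|k|<1)}+\big\||k|\hat U\big\|_{L_2(|k|>1)}<\infty .
$$

Up to constants, these norms increase with $q$ and dominate $\|U\|_{H^1(B_2)}$. For $q>6/5$, the Hölder and Hausdorff–Young inequalities give

$$
\|\hat U\|_q+\|U\|_{q/(q-1)}\le C\|U\|_{(q)} . \tag{4.2}
$$

Let $\Pi$ be the orthogonal projection of $V$ onto $V_0^\perp$. Since $Z-E_1Z\in V_0$, we have $\Pi=\Pi E_1$. This formula extends $\Pi$ to a bounded map $Y_q\to V_0^\perp$.

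For $S\in V_0^\perp$, the distribution $\mu_S:g\mapsto\int\nabla S:\nabla E_1g$ is supported in $\overline{B_2}$ and is bounded by $C\|S\|_V\|g\|_{H^1(B_2)}$. It agrees with $(S,\cdot)_V$ on $V$. Therefore

$$
|k|^2\hat S=\mathbb P\hat\mu_S,\qquad\sup_{|k|\le1}\big(|\hat\mu_S|+|\nabla\hat\mu_S|\big)\le C\|S\|_V,\qquad\hat\mu_S(0)\cdot\zeta=-(S,W\zeta)_V . \tag{4.3}
$$

*Step 2: operators.* Let $0<|\xi|\le1$ and $\sigma_\xi(k)=|k|^2+i\xi\cdot k$. For $s>1$, the mean of $|\sigma_\xi|^{-s}$ over the sphere $|k|=r$ is at most $Cr^{-2s}\min(1,r/|\xi|)$. Integration in $r$ gives

$$
\|1/\sigma_\xi\|_s\le C|\xi|^{3/s-2}\quad(\tfrac32<s<2),\qquad\big\||k|/\sigma_\xi\big\|_s\le C|\xi|^{3/s-1}\quad(3<s<4). \tag{4.4}
$$

For $h\in\mathbf R^3$, let $A_{\xi,h}$ be the Fourier multiplier with symbol $-ih\cdot k/\sigma_\xi$, and let $A_\xi=A_{\xi,\xi}$. Let $Q_\xi(K,K')$ be the result of applying the multiplier $-\mathbb P/\sigma_\xi$ to $\sum_j\partial_j(K_jK')$.

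The symbol of $A_\xi$ is bounded by $\min(1,|\xi|/|k|)$, and that of $I+A_\xi$ is $|k|^2/\sigma_\xi$. For $S\in V_0^\perp$, (4.3) and (4.4) therefore give

$$
\begin{aligned}
&\|S\|_{(q)}\le C\|S\|_V,\qquad\|A_\xi S\|_{(q)}\le C|\xi|^{3/q-2}\|S\|_V&&(1<q<\tfrac32),\\
&\|S+A_\xi S\|_{(q)}\le C|\xi|^{3/q-2}\|S\|_V&&(\tfrac32<q<2).
\end{aligned} \tag{4.5}
$$

Young's convolution inequality, Hölder's inequality and (4.4) with $s=10/3$ give, uniformly in $q\in(1,2]$,

$$
\big\|\widehat{Q_\xi(K,K')}\big\|_q\le C|\xi|^{-1/10}\|\hat K\|_{10/7}\|\hat K'\|_q . \tag{4.6}
$$

Also $\|Q_\xi(K,K')\|_V\le\|K\otimes K'\|_2\le\|K\|_{10/3}\|K'\|_5$. Both bounds hold for $Q_\xi(K',K)$ as well. By (4.2), for $q\in\{5/4,10/7\}$,

$$
\|Q_\xi(K,K')\|_{(q)}+\|Q_\xi(K',K)\|_{(q)}\le C|\xi|^{-1/10}\|K\|_{(10/7)}\|K'\|_{(q)} . \tag{4.7}
$$

Finally, Hölder's inequality and (4.4) with $s=15/4$ give

$$
\|A_{\xi,h}K\|_{(5/4)}\le C|h|\,|\xi|^{-1/5}\|K\|_{(15/8)} . \tag{4.8}
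$$

*Step 3: proof of (i).* We solve for $U$ the equation

$$
U=A_\xi S+Q_\xi(K,K),\qquad\text{where }S=W\xi-\Pi U,\quad K=S+U . \tag{4.9}
$$

On the ball $\|U\|_{(10/7)}\le|\xi|$ we have $\|S\|_V+\|K\|_{(10/7)}\le C|\xi|$. By (4.5) and (4.7), the right-hand side of (4.9) has norm at most $C|\xi|^{11/10}$ there, and Lipschitz constant at most $C|\xi|^{1/10}$. For small $\xi\neq0$ we thus obtain a fixed point $U_\xi$, with associated fields $S_\xi$ and $K_\xi$. For $\xi=0$ we take all three fields to be zero.

The identity $K=(S+A_\xi S)+Q_\xi(K,K)$ shows that $\|K\|_V\le C|\xi|$. By (4.6), the linear operator $Q_\xi(K,\cdot)$ has norm at most $1/2$ for each of the norms $\|\hat{\cdot}\|_q$. Summing the Neumann series and using (4.5), we get

$$
\|K_\xi\|_{(q)}\le C|\xi|^{3/q-1}\qquad(\tfrac32<q<2). \tag{4.10}
$$

With $q=15/8$ and (4.2), this gives $\|\hat K\|_{3/2}+\|K\|_3\le C|\xi|^{3/5}$.

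The same identity can be written as

$$
\sigma_\xi\hat K+\mathbb P\,\widehat{K\cdot\nabla K}=|k|^2\hat S . \tag{4.11}
$$

Since $|\xi\cdot k|\le|\sigma_\xi|$ and $K\otimes K\in L_2$, it follows that $K\in X_\xi$ and $N_\xi(K;Z)=(S,Z)_V$ for all $Z\in V$. Moreover $\Pi K=W\xi$, so $K=-\xi$ on $\omega$. Hence (2.3) holds with

$$
F(\xi)\cdot\zeta=(S_\xi,W\zeta)_V=M\xi\cdot\zeta-(\Pi U_\xi,W\zeta)_V . \tag{4.12}
$$

For $K',Z\in X_\xi$ we have

$$
\langle\xi\cdot\nabla Z,Z\rangle=0,\qquad\int(K'\cdot\nabla Z)\cdot Z=0 . \tag{4.13}
$$

The first identity follows from Plancherel's theorem. The second follows by approximating $Z$ in $V$ by test fields, since $K'\in L_3$. If $K'$ is another exterior flow, then $Z=K'-K\in V_0$ and

$$
0=N_\xi(K';Z)-N_\xi(K;Z)=\|Z\|_V^2-\int(Z\cdot\nabla Z)\cdot K\ge(1-C\|K\|_3)\|Z\|_V^2 .
$$

This monotonicity proves uniqueness.

*Step 4: proof of (ii).* For $\xi\ne0$ write $K^h=K_{\xi+h}-K_\xi$, and define $S^h$ and $U^h$ in the same way. Subtracting two copies of (4.11) gives

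$$
U^h=A_\xi S^h+Q_\xi(K_{\xi+h},K^h)+Q_\xi(K^h,K_\xi)+A_{\xi,h}K_{\xi+h} . \tag{4.14}
$$

Since $S^h=Wh-\Pi U^h$, we have $\|S^h\|_V+\|K^h\|_{(5/4)}\le C(|h|+\|U^h\|_{(5/4)})$. By symmetry we may assume that $\eta=\xi+h$ satisfies $|\eta|\le|\xi|$. Then (4.5), (4.7), (4.8) and (4.10) yield

$$
\|U^h\|_{(5/4)}\le C|\xi|^{2/5}\big(|h|+\|U^h\|_{(5/4)}\big).
$$

We absorb the last term and obtain (4.1) from (4.12). We also obtain $\|K_\eta-K_\xi\|_{(5/4)}\le C|\eta-\xi|$.

*Step 5: proof of (iii).* By the characterisation of Hölder spaces through second differences, it suffices to show that

$$
|F(\xi+h)+F(\xi-h)-2F(\xi)|\le C|h|^{11/10}\qquad\text{for small }\xi\text{ and }h .
$$

For $|h|\ge|\xi|$ this follows from (4.1). Let $|h|<|\xi|$, and put $U^*=U^h+U^{-h}$ and $K^*=K^h+K^{-h}=U^*-\Pi U^*$. Adding (4.14) for $h$ and $-h$ gives

$$
U^*=-A_\xi\Pi U^*+Q_\xi(K_\xi,K^*)+Q_\xi(K^*,K_\xi)+\sum_\pm\Big(Q_\xi(K^{\pm h},K^{\pm h})\pm A_{\xi,h}K^{\pm h}\Big).
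$$

The first three terms are absorbed as before. Thus

$$
\|U^*\|_{(5/4)}\le C|h||\xi|^{-1/5}\sum_\pm\|K^{\pm h}\|_{(15/8)} .
$$

Interpolation with $q=135/68<2$ and (4.10) give

$$
\|K^{\pm h}\|_{(15/8)}\le C\|K^{\pm h}\|_{(5/4)}^{1/10}\|K^{\pm h}\|_{(q)}^{9/10}\le C|h|^{1/10}|\xi|^{9/20}.
$$

Hence $\|U^*\|_{(5/4)}\le C|h|^{11/10}$, and (4.12) finishes the proof. ∎

### 4.2 Projection of the exterior flow

The following definition and lemma adapt the projection of [12].

**Definition 4.2.** Let $|\eta|\le r_1$ and $L\ge2$. The projection $P_L(K_\eta)$ is the minimiser of $\|\varphi-K_\eta\|_{X_\eta}$ among all $\varphi\in V$ that vanish outside $B_L$ and equal $-\eta$ on $\omega$.

The admissible fields form a closed affine subspace of $H_0^1(B_L)^3$ that contains $E_1K_\eta$. The squared distance is continuous, coercive and strictly convex on this subspace, so the minimiser exists and is unique.

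**Lemma 4.3.** We have $P_L(K_\eta)\to K_\eta$ in $X_\eta$ as $L\to\infty$. Likewise, $W\zeta$ is a limit in $V$ of compactly supported fields that equal $-\zeta$ on $\omega$.

*Proof.* The fields with Fourier transform $\mathbf 1_{\{|k|>1/j\}}\hat K_\eta$ are solenoidal and lie in $H^1$. They converge to $K_\eta$ in $X_\eta$ by dominated convergence; for the $L_3$ norm we use $\hat K_\eta\in L_{3/2}$.

Solenoidal test fields are dense among the solenoidal fields of $H^1(\mathbf R^3)^3$, and the $H^1$ norm dominates the $X_\eta$ norm. Hence there are solenoidal test fields $\varphi_j\to K_\eta$ in $X_\eta$. The fields $\varphi_j+E_1(K_\eta-\varphi_j)$ have the same limit by (3.1), and each of them is admissible for large $L$. This proves the first claim. The same argument in the norm of $V$ proves the second. ∎

Let $z$ be a cell field on $B_\ell$, and let $\Psi\in V$ vanish outside $B_{\ell/2}$. Each obstacle will contribute to $\mathcal I$ a term

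$$
G(\xi,\Psi,z)=\int\nabla\Psi:\nabla z+\big((\xi+\Psi+z)\cdot\nabla\Psi\big)\cdot z\,dy .
$$

In the next lemma, $\xi$ stands for the velocity of the limit flow, $\xi+\bar z$ for the true ambient velocity, and $\eta$ for the velocity that determines the wake. We put $\theta=1/(4+4c_0)$.

**Lemma 4.4.** There are $r_0\in(0,r_1/2]$ and a linear map $W^\sharp:\mathbf R^3\to V$, depending only on $\omega$, with the following properties.

The field $W^\sharp\zeta$ has compact support and equals $-\zeta$ on $\omega$. For every $\delta>0$ and $|\eta|\le2r_0$ there is a compactly supported $K_\eta^\sharp\in V$, with $K_\eta^\sharp=-\eta$ on $\omega$, $\|K_\eta^\sharp\|_4\le C$ and $K_0^\sharp=0$, such that $\Psi=K_\eta^\sharp+W^\sharp(\xi-\eta)$ satisfies

$$
|G(\xi,\Psi,z)-F(\xi)\cdot\bar z|\le\theta\big(g+|\xi-\eta|\big)g+C\big(\delta+\|K_\eta^\sharp\|_2\,|\xi+\bar z-\eta|\big)g . \tag{4.15}
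$$

This holds for all $|\xi|\le r_0$ and all cell fields $z$, provided $B_{\ell/2}$ contains the supports of $K_\eta^\sharp$ and of the fields $W^\sharp\zeta$.

*Proof.* Let $\gamma>0$. Applying Lemma 4.3 to three basis vectors, we find $W^\sharp$ with

$$
\|W^\sharp\zeta-W\zeta\|_V\le\gamma|\zeta|,\qquad\|W^\sharp\zeta\|_{H^1}\le C_\gamma|\zeta| .
$$

Take $K_\eta^\sharp=P_L(K_\eta)$ with $L$ so large that $\|K_\eta^\sharp-K_\eta\|_{X_\eta}\le\min(\delta,|\eta|)$. Then $\|K_\eta^\sharp\|_3+\|K_\eta^\sharp\|_6\le Cr_0^{3/5}$.

Write $\zeta=\xi-\eta$ and $m=\xi+\bar z$, and let $Z$ be as in (3.2). We integrate the convective term by parts and use $z=\bar z+Z$ on $B_{\ell/2}$. This gives

$$
G=(\Psi,Z)_V-\int\big((m+\Psi+Z)\cdot\nabla Z\big)\cdot\Psi=N_\eta(K_\eta^\sharp;Z)+(W^\sharp\zeta,Z)_V-\sum_{j,l}\int\mathcal T_{jl}\,\partial_jZ_l,
$$

where

$$
\mathcal T=(m-\eta)\otimes K_\eta^\sharp+m\otimes W^\sharp\zeta+\big(\Psi\otimes\Psi-K_\eta^\sharp\otimes K_\eta^\sharp\big)+Z\otimes\Psi .
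$$

Since $Z=-\bar z$ on $\omega$, equation (2.3) and the choice of the projections give

$$
|N_\eta(K_\eta^\sharp;Z)-F(\eta)\cdot\bar z|\le C\delta g,\qquad|(W^\sharp\zeta,Z)_V-M\zeta\cdot\bar z|\le C\gamma|\zeta|g .
$$

By (4.1), $|F(\eta)+M\zeta-F(\xi)|\le Cr_0^{2/5}|\zeta|$.

To bound $\mathcal T$, we use $|m|\le r_0+c_0g$ and $|\zeta|\le3r_0$ in the second term, and Hölder's inequality with exponents $3$ and $6$ in the last two. We find

$$
\|\mathcal T\|_2\le|m-\eta|\,\|K_\eta^\sharp\|_2+C_\gamma r_0^{3/5}(|\zeta|+g).
$$

This proves (4.15) with $C\gamma+C_\gamma r_0^{2/5}$ in place of $\theta$. We choose first $\gamma$ and then $r_0$ small. ∎

We also take $r_0$ so small that, by (4.1), $F$ is strongly monotone on $\overline{B_{r_0}}$.

**Remark 4.5.** An exterior flow with nonzero drag is not in $L_2$ [10], so $\|K_\eta^\sharp\|_2$ is unbounded as $\delta\to0$. With the obvious choice $\eta=\xi$, the last term of (4.15) could not be absorbed by the dissipation $g^2$. This is why $\eta$ has to follow $\xi+\bar z$.

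### 4.3 Analysis of the ambient velocity

Let $\bar u_i(t)$ be the mean of $u_\varepsilon(t)$ over $\mathsf D_i$. We show that, up to a small error, these means vary slowly compared with the time scale $a$ of a wake.

**Lemma 4.6.** Let $0<s<1$. There are absolutely continuous functions $m_i:[0,T]\to\mathbf R^3$ such that, with $C$ independent of $\varepsilon$,

$$
\varepsilon^3\sum_i\int_0^T|m_i-\bar u_i|^2dt\le C\frac a\varepsilon,\qquad\varepsilon^3\sum_i\int_0^T|m_i'|\,dt\le C\varepsilon^{-1-s}.
$$

*Proof.* Fix $\varrho\in C_c^\infty(B_{1/2})$ with $\int\varrho=1$, and let $\varrho_i=\varrho((\cdot-x_i)/\varepsilon)$. For a family of vectors $c=(c_i)$ put

$$
\phi_c=\mathbb P\sum_ic_i\varrho_i,\qquad e_c=\sum_i\big(E_a[\phi_c(x_i+\cdot)]\big)(\cdot-x_i),\qquad\psi_c=\phi_c-e_c\in V_\varepsilon .
$$

We define $m_i$ by requiring that $\varepsilon^3\sum_im_i(t)\cdot c_i=\int u_\varepsilon(t)\cdot\psi_c$ for all $c$.

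The field $e_c$ is supported in $\Sigma=\bigcup_i(x_i+B_{2a})$, and $|\Sigma|\le C(a/\varepsilon)^3$. Since $u_\varepsilon$ vanishes on the obstacles, Poincaré's inequality gives

$$
\|u_\varepsilon\|_{L_2(\Sigma)}\le Ca\|\nabla u_\varepsilon\|_2 . \tag{4.16}
$$

We have $\int u_\varepsilon\cdot\phi_c=\sum_ic_i\cdot\int\varrho_iu_\varepsilon$ and $\|e_c\|_2^2\le C\|\phi_c\|_2^2\le C\varepsilon^3\sum_i|c_i|^2$. By (4.16) and Poincaré's inequality on each $\mathsf D_i$,

$$
\varepsilon^3\sum_i(m_i-\bar u_i)\cdot c_i\le C\varepsilon\|\nabla u_\varepsilon\|_2\Big(\varepsilon^3\sum_i|c_i|^2\Big)^{1/2}.
$$

The first claim follows from (3.4), because $\varepsilon^2/b^2=a/\varepsilon$.

Now let $\max_i|c_i|\le1$. The projection $\mathbb P$ is bounded on $C^{0,s}(\mathsf D)$ and commutes with derivatives. Together with (3.1), this gives

$$
\|\phi_c\|_\infty+\varepsilon\|\nabla\phi_c\|_\infty+\|e_c\|_\infty+a\|\nabla e_c\|_\infty\le C\varepsilon^{-s}.
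$$

In view of the bound on $|\Sigma|$, we also have $\|\nabla\psi_c\|_2\le C\varepsilon^{-1-s}$. We test (2.1) with $\psi_c$ and use (4.16). This shows that the $m_i$ are absolutely continuous and that, for almost every $t$,

$$
\varepsilon^3\sum_im_i'\cdot c_i\le C\varepsilon^{-s}\Big(\varepsilon^{-1}\|u_\varepsilon\|_2^2+a\|\nabla u_\varepsilon\|_2^2+\varepsilon^{-1}a\|\nabla u_\varepsilon\|_2+\kappa^{-1}\|f\|_2\Big).
$$

Here $a=\kappa^{-1}b^2$, $\kappa^{-1}\le\varepsilon^{-1}$ and $a\le b$. We maximise over $c$, integrate in time and use (3.4). ∎

### 4.4 Passage to the limit

Let $\kappa_0=\lim\kappa$. It equals $0$ for $\alpha<3/2$ and $1$ for $\alpha=3/2$.

**Theorem 4.7.** Let $v\in C^\infty([0,T]\times\mathsf D)^3$ be solenoidal with $|v|\le r_0$, and put

$$
\mathcal R(v)=\mathbb P\big(f-\kappa_0(\partial_tv+v\cdot\nabla v)-nF(v)\big).
$$

Then, with $C$ depending only on $\omega$ and $n$,

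$$
\begin{aligned}
&\limsup_{\varepsilon\to0}\Big(\kappa\sup_{t\le T}\|u_\varepsilon-v\|_2^2+\int_0^T\|u_\varepsilon-v\|_2^2\Big)\\
&\qquad\le Ce^{C\kappa_0T\|\nabla v\|_\infty}\Big(\limsup_{\varepsilon\to0}\kappa\|u_\varepsilon^0-v(0)\|_2^2+\int_0^T\|\mathcal R(v)\|_2^2\Big).
\end{aligned}
$$

*Proof.* Fix $\delta\in(0,1/2)$. Constants $C_\delta$ may depend on $\delta$, $v$ and the data. The symbol $o(1)$ refers to $\varepsilon\to0$ with all of these fixed.

*Step 1: choice of the wakes.* With the fields of Lemma 4.4, put $\rho_\eta=\delta/(1+\|K_\eta^\sharp\|_2)$. Choose a finite set $\mathcal H\subset\overline{B_{2r_0}}$ containing $0$ such that the balls $\eta+B_{\rho_\eta}$, $\eta\in\mathcal H$, cover $\overline{B_{2r_0}}$. Let $\rho=\min_{\mathcal H}\rho_\eta$. Fix $L\ge2$ such that $B_L$ contains the supports of all $W^\sharp\zeta$ and of all $K_\eta^\sharp$ with $\eta\in\mathcal H$. None of these choices depends on $\varepsilon$. We take $\varepsilon$ so small that $\ell=\varepsilon/(2a)>2L$.

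Divide $[0,T]$ into intervals $J_j=[j\tau,(j+1)\tau]$ with $\frac12\sqrt{a\varepsilon}\le\tau\le\sqrt{a\varepsilon}$. Apply Lemma 4.6 with $s=(\alpha-1)/4$. Call a pair $(i,j)$ *bad* if $\int_{J_j}|m_i'|>\rho$, and *good* otherwise. Then

$$
\varepsilon^3\tau\,\#\{\text{bad pairs}\}\le C_\delta\,\tau\varepsilon^{-1-s}=o(1). \tag{4.17}
$$

If $(i,j)$ is good and $|m_i(j\tau)|\le2r_0$, choose $\eta_{ij}\in\mathcal H$ with $|m_i(j\tau)-\eta_{ij}|<\rho_{\eta_{ij}}$. In all other cases put $\eta_{ij}=0$.

*Step 2: the comparison field.* Let $\xi_i(t)=v(t,x_i)$ and $\vartheta(t)=\min\{1,\operatorname{dist}(t,\tau\mathbf Z)/(\delta\tau)\}$. For $t\in J_j$ define

$$
\Psi_i^0=W^\sharp\xi_i,\qquad\Psi_i^1=K^\sharp_{\eta_{ij}}+W^\sharp(\xi_i-\eta_{ij}),\qquad\Psi_i=(1-\vartheta)\Psi_i^0+\vartheta\Psi_i^1 .
$$

Since $\vartheta$ vanishes at the ends of each $J_j$, the field $\Psi_i$ is Lipschitz in time. Put

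$$
\tilde v=v-\sum_i\big(E_{La}[v(t,x_i+\cdot)-\xi_i]\big)(\cdot-x_i),\qquad w=\tilde v+\sum_i\Psi_i\Big(t,\frac{\cdot-x_i}a\Big).
$$

Then $\tilde v=\xi_i$ on $x_i+B_{La}$ and $\Psi_i=-\xi_i$ on $\omega$. Hence $w\in W^{1,\infty}(0,T;V_\varepsilon)$.

By (3.1), $\|\nabla\tilde v\|_\infty\le C\|\nabla v\|_\infty$, and $\tilde v$ and $\partial_t\tilde v$ are bounded independently of $\varepsilon$. Moreover $w=\tilde v=v$ outside a set of measure $C_\delta(a/\varepsilon)^3$, and $\|w-\tilde v\|_2^2\le C_\delta(a/\varepsilon)^3$. Consequently, uniformly in $t$,

$$
\|w-v\|_2+\|\partial_t\tilde v+w\cdot\nabla\tilde v-\partial_tv-v\cdot\nabla v\|_2=o(1). \tag{4.18}
$$

Let $z=u_\varepsilon-w$. On $B_L$ we have $u_\varepsilon(x_i+a\,\cdot)=\xi_i+\Psi_i+z_i$. Since $\kappa a^2=b^2a=\varepsilon^3$, a change of variables in Lemma 3.2 gives

$$
\begin{aligned}
\mathcal I={}&\int_{\mathsf D}f\cdot z-\kappa\big(\partial_t\tilde v+(w+z)\cdot\nabla\tilde v\big)\cdot z-b^2\nabla\tilde v:\nabla z\\
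&-\varepsilon^3\sum_i\Big(G(\xi_i,\Psi_i,z_i)+a\int\partial_t\Psi_i\cdot z_i\,dy\Big).
\end{aligned} \tag{4.19}
$$

*Step 3: the cell terms.* Put $\lambda_i=|\xi_i+\bar z_i-m_i|$. In $\mathsf D_i$ the field $w-v$ is solenoidal and compactly supported, so it has mean zero. Thus $|\xi_i+\bar z_i-\bar u_i|\le\varepsilon\|\nabla v\|_\infty$, and Lemma 4.6 gives

$$
\varepsilon^3\sum_i\int_0^T\lambda_i^2=o(1). \tag{4.20}
$$

Let $(i,j)$ be good, $t\in J_j$ and $\eta=\eta_{ij}$. There are two cases.

- If $|m_i(j\tau)|\le2r_0$, then $|\xi_i+\bar z_i-\eta|\le\lambda_i+2\rho_\eta$.
- If $|m_i(j\tau)|>2r_0$, then $\eta=0$, $K_\eta^\sharp=0$ and $|\xi_i|\le r_0\le|\bar z_i|+\lambda_i+\rho$.

In both cases,

$$
|\xi_i-\eta|\le c_0g_i+\lambda_i+2\delta,\qquad\|K_\eta^\sharp\|_2\,|\xi_i+\bar z_i-\eta|\le2\delta+C_\delta\lambda_i .
$$

So (4.15) and the choice of $\theta$ yield

$$
|G(\xi_i,\Psi_i^1,z_i)-F(\xi_i)\cdot\bar z_i|\le\tfrac14g_i^2+(C\delta+C_\delta\lambda_i)g_i .
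$$

For $\Psi_i^0$, (4.15) with $\eta=0$ gives the bound $\frac14g_i^2+Cg_i$ on every interval. For bad pairs we have $\Psi_i^1=\Psi_i^0$.

The only part of $G$ that is not linear in $\Psi$ is $-\int(\Psi\cdot\nabla z)\cdot\Psi$. Hence $G(\xi_i,\Psi_i,z_i)$ differs from the convex combination of its values at $\Psi_i^0$ and $\Psi_i^1$ by at most

$$
\vartheta(1-\vartheta)\|\Psi_i^1-\Psi_i^0\|_4^2\,g_i\le C(1-\vartheta)g_i .
$$

Finally, $\|\partial_t\Psi_i\|_2\le C_\delta/\tau$, and $\|z_i\|_{L_2(B_L)}\le C_\delta g_i$ by (3.2). Altogether,

$$
\Big|G(\xi_i,\Psi_i,z_i)+a\int\partial_t\Psi_i\cdot z_i\,dy-F(\xi_i)\cdot\bar z_i\Big|\le\tfrac14g_i^2+\beta_ig_i, \tag{4.21}
$$

where, on $J_j$,

$$
\beta_i=C\big(\delta+(1-\vartheta)+\mathbf 1_{(i,j)\text{ bad}}\big)+C_\delta(\lambda_i+a/\tau).
$$

Let $\beta=(\varepsilon^3\sum_i\beta_i^2)^{1/2}$. The set $\{\vartheta<1\}$ has measure $2\delta T$, and $a/\tau\to0$. With (4.17) and (4.20) we obtain

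$$
\int_0^T\beta^2\le CT\delta+o(1). \tag{4.22}
$$

*Step 4: conclusion.* Insert (4.21) into (4.19). We use (3.3), (4.18) and Lemma 3.1 with the Lipschitz field $\Phi=F(v(t))$. This gives

$$
\mathcal I\le\big(C\|\mathcal R(v)\|_2+\beta+o(1)\big)\,b\|\nabla z\|_2+\tfrac14b^2\|\nabla z\|_2^2+C\kappa\|\nabla v\|_\infty\|z\|_2^2 .
$$

Young's inequality, Lemmas 3.1 and 3.2, and (4.22) now yield, for some $c>0$,

$$
\begin{aligned}
\kappa\|z(t)\|_2^2+c\int_0^t\|z\|_2^2\le{}&\kappa\|z(0)\|_2^2+C\int_0^T\|\mathcal R(v)\|_2^2+CT\delta+o(1)\\
&+C\kappa\|\nabla v\|_\infty\int_0^t\|z\|_2^2 .
\end{aligned}
$$

If $\kappa_0=0$, the last term is absorbed for small $\varepsilon$. If $\kappa_0=1$, we apply Gronwall's lemma. It remains to replace $w$ by $v$ using (4.18), and to let first $\varepsilon\to0$ and then $\delta\to0$. ∎

*Proof of parts (a) and (b) of the Main Theorem.* Extend $u$ in time by even reflection and mollify it in $(t,x)$. This gives smooth solenoidal fields $v_j$ with $|v_j|\le r_0$ and $v_j\to u$ in $L_2$. By (4.1), $F(v_j)\to F(u)$ in $L_2$.

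In case (a) it follows that $\mathcal R(v_j)\to0$ in $L_2$. Since $\kappa_0=0$, the exponential in Theorem 4.7 equals $1$ and the initial term vanishes.

In case (b) we also have $\|\nabla v_j\|_\infty\le\|\nabla u\|_\infty$, and $v_j\to u$ in $H^1((0,T)\times\mathsf D)$, hence in $C([0,T];L_2)$. So again $\mathcal R(v_j)\to0$ in $L_2$.

In both cases we apply Theorem 4.7 to $v_j$ and let $j\to\infty$. ∎

## 5 Comparison with Forchheimer's formula and solvability of the limit equations

### 5.1 Computation of the quadratic term

Formula (2.6) is due to Oseen for a ball and to Brenner [4] for a general body; see [8] for a rigorous singular perturbation analysis. We give a short proof that requires no regularity of $\omega$.

*Proof of part (c) of the Main Theorem.* Regularity and monotonicity were shown in Section 4. We test (2.3) with $K_\xi$ and use (4.13) and $K_\xi-W\xi\in V_0$. This gives

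$$
F(\xi)\cdot\xi=\|K_\xi\|_V^2=M\xi\cdot\xi+\|K_\xi-W\xi\|_V^2 .
$$

We have $\|Q_\xi(K_\xi,K_\xi)\|_V\le C|\xi|^2$. Together with (4.9) and (4.5) for $q=9/8$, this shows that $\|\Pi U_\xi\|_V\le C|\xi|^{5/3}$. Since $A_\xi$ has norm at most $1$ on $V$,

$$
K_\xi-W\xi=U_\xi-\Pi U_\xi=A_\xi W\xi+O(|\xi|^{5/3})\qquad\text{in }V .
$$

The frequencies $|k|>1$ contribute $O(|\xi|^4)$ to $\|A_\xi W\xi\|_V^2$. For $|k|\le1$, (4.3) gives $|k|^2\widehat{W\xi}=-\mathbb PM\xi+O(|\xi||k|)$. In polar coordinates $k=r\nu$ we therefore obtain

$$
\begin{aligned}
\|A_\xi W\xi\|_V^2&=\frac1{(2\pi)^3}\int_{S^2}|\mathbb P(\nu)M\xi|^2\int_0^1\frac{(\xi\cdot\nu)^2}{r^2+(\xi\cdot\nu)^2}\,dr\,d\nu+o(|\xi|^3)\\
&=\frac{|\xi|^3}{16\pi^2}\int_{S^2}|e\cdot\nu|\big(|Me|^2-(Me\cdot\nu)^2\big)\,d\nu+o(|\xi|^3).
\end{aligned}
$$

Now (2.6) follows from

$$
\int_{S^2}|e\cdot\nu|\,d\nu=2\pi,\qquad\int_{S^2}|e\cdot\nu|\,\nu\otimes\nu\,d\nu=\frac\pi2(I+e\otimes e).
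$$

For $\omega=B_1$, uniqueness implies that $F$ commutes with rotations. Thus $F(\xi)$ is parallel to $\xi$, and the last claim follows from $M=6\pi I$. ∎

Consider spheres of radius $a$ and volume fraction $\phi$ in a fluid of density $\rho_f$ and dynamic viscosity $\mu_f$. In physical units, (2.4) then reads

$$
f-\nabla p=\frac{9\mu_f\phi}{2a^2}\,u+\frac{27\rho_f\phi}{16a}\,|u|u+o(|u|^2).
$$

The first two terms form Forchheimer's law. As in the empirical formula, the second coefficient does not involve the viscosity.

### 5.2 Solvability of the limit equations

**Proposition 5.1.** Let $s=1/10$.

(i) Let $n\in C^{0,s}(\mathsf D)$, and let the norm of $f$ in $L_\infty(0,T;C^{0,s})$ be smaller than a constant depending on $\omega$ and $n$. Then (2.4) has exactly one solution $u$ with $|u|\le r_0$.

(ii) Let $n\in C^{1,s}(\mathsf D)$ and $f\in C([0,T];C^{1,s})$. Let $u^0\in C^{1,s}$ be solenoidal with $\|u^0\|_\infty<r_0$. Then, on some interval $[0,T']$, (2.5) has a solution with initial value $u^0$ that satisfies the hypotheses of part (b).

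*Proof.* (i) The linear system $nMu+\nabla p=g$, $\operatorname{div}u=0$ reduces to the scalar equation $\operatorname{div}((nM)^{-1}(\nabla p-g))=0$. Its solution operator $\mathcal S:g\mapsto u$ is bounded on $L_2$, and on $C^{0,s}$ by Schauder's estimates.

The set of fields with $\|u\|_{L_\infty(0,T;C^{0,s})}\le r$ is closed in $L_2$. By (4.1), if first $r\le r_0$ and then $f$ are small, the map

$$
u\mapsto\mathcal S\big(f-n(F(u)-Mu)\big)
$$

preserves this set and is a contraction in $L_2$. Its fixed point solves (2.4). Uniqueness follows from the strong monotonicity of $F$.

(ii) We use the classical Hölder theory of the Euler equations [2, Chapter 7]. If the initial value and the force are bounded in $C^{1,s}$, then on a time interval depending only on these bounds there is a unique solution. Its $C^{1,s}$ norm is at most $C(1+\|u^0\|_{C^{1,s}})$, and $\partial_tu$ is bounded in terms of the same data.

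Consider the fields $v\in C([0,T'];L_2)$ that obey this $C^{1,s}$ bound and satisfy $|v|\le r_0$. They form a closed set, on which $nF(v)$ is bounded in $C^{1,s}$ by Theorem 4.1(iii). Map $v$ to the Euler solution with initial value $u^0$ and force $f-nF(v)$. For small $T'$ this map preserves the set. By the $L_2$ estimate for the difference of two solutions and (4.1), it is also a contraction in $C([0,T'];L_2)$. Its fixed point is the required solution. ∎

## Conclusion

We have derived nonlinear Darcy and Euler–Brinkman laws from the Navier–Stokes equations for dilute arrays at a fixed particle Reynolds number below a shape-dependent threshold. Their leading nonlinearity is Forchheimer's term. The projection of the exterior flow replaces pointwise estimates of the wake, and aligning the wakes with the true solution compensates for their infinite energy. We have not addressed rates of convergence, outer walls, or Reynolds numbers above the threshold.
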